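# Edge coloring in time $2^{O(n^{1.98})}$ by meeting in the middle

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is a well-known open problem whether the chromatic index of an $n$-vertex simple graph can be computed in time $2^{o(n^2)}$. We give a deterministic algorithm that runs in time $2^{O(n^{1.98})}$ and polynomial space. Its space-saving recursion adapts the meet-in-the-middle scheme that Kowalik and Socała used for channel assignment, in which two halves of an instance interact only through a small amount of data per vertex. A new structure theorem makes this data small enough: every $K$-edge-colorable graph is the edge-disjoint union of $O(n^{39/40})$ bipartite graphs whose maximum degrees sum to at most $K$.

## 1. Introduction

Graphs are simple unless called multigraphs. The input graph has $n$ vertices and $m$ edges. Its chromatic index is the least number of matchings that cover its edges. Computing it is NP-hard [13].

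### Previous results

Björklund, Husfeldt and Koivisto [4] compute the chromatic index in time $2^m n^{O(1)}$. Björklund, Husfeldt, Kaski and Koivisto [5] achieve this in polynomial space. Akmal and Koana [1] improved the time to $2^{m-3n/5}n^{O(1)}$ with a randomized algorithm. In the worst case all these bounds are $2^{\Theta(n^2)}$. Chen, Folz and Shan [6] recently gave a polynomial-time algorithm for the special case of maximum degree at least about $n/4$.

Kowalik and Socała [16] call the existence of a $2^{o(n^2)}$-time algorithm "a notorious open problem". Kulikov and Mihajlin [17] also state it as open, and prove barriers to a negative answer.

Subexponential algorithms for 3-SAT were reported in October 2026. They do not save a fixed power in the exponent (see [18]), so applying them to an encoding with $\Omega(m)$ variables does not give time $2^{O(n^{2-\varepsilon})}$. We do not use them. To our knowledge, no bound $2^{O(n^{2-\varepsilon})}$ was known for any $\varepsilon>0$.

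### New results

**Theorem 1.** An optimal edge coloring of an $n$-vertex graph can be computed deterministically in time
$$2^{O(n^{79/40}\log^2 n)}\le 2^{O(n^{1.98})}$$
and polynomial space. The same bounds, up to a factor polynomial in the input length, hold for finding a maximum-weight $K$-edge-colorable subgraph, given $K$ and nonnegative integer edge weights.

By Kőnig's theorem, a bipartite graph of maximum degree $D$ is $D$-edge-colorable. So a partition into bipartite graphs whose maximum degrees sum to $K$ certifies $K$-edge-colorability. We show that a certificate with few graphs always exists.

**Theorem 2.** There is a constant $C$ such that every $K$-edge-colorable $n$-vertex graph is the edge-disjoint union of at most $Cn^{39/40}$ bipartite graphs whose maximum degrees sum to at most $K$.

This follows from the regular case. A *1-factorization* is a partition of the edges into perfect matchings.

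**Theorem 3.** For all sufficiently large $n$, every $n$-vertex graph with a 1-factorization is the edge-disjoint union of at most $n^{39/40}$ regular bipartite spanning subgraphs.

Such decompositions were known for strong spectral expanders, by Ferber and Jain [10] and, with logarithmically many subgraphs, by Ferber, Frederickson, Mao, Yepremyan and Zhu [9]. Theorem 3 assumes no expansion, and its hypothesis is necessary.

Theorem 1 also conditionally separates edge coloring from list edge coloring. The reduction in [16] turns a 3-SAT formula with $N$ variables and clauses into a list edge coloring instance with $O(\sqrt N)$ vertices. A $2^{O(n^{2-\varepsilon})}$-time algorithm for the list version would therefore refute the Satisfiability Hypothesis of Stearns and Hunt (see [18]).

### Method and credits

Kowalik and Socała [15] apply meet-in-the-middle [14] to channel assignment. They cut the instance into halves and describe the interaction by a bounded function $f$ on the vertices. They then combine an optimum for $f$ on one half with an optimum for a complementary function on the other.

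For edge coloring, the obvious interface between two halves of the edge set is the set of colors used at each vertex. This can take $\Theta(n^2)$ bits, so nothing is gained. Theorem 2 replaces it by $O(n^{39/40})$ counters per vertex, which gives the time bound. A similar split into halves, applied recursively, keeps the space polynomial.

Most of the new work is in Theorem 3. Its proof borrows several ideas:

- dependent random choice [11];
- contraction of vertex sets, as in Hilton's amalgamations [12];
- exchanging subsets with equal sums [7], and finding them by sunflowers [8];
- distributing edges among random bipartitions [10].

## 2. The algorithm

**Proof of Theorem 2 from Theorem 3.** Every $n$-vertex graph is $n$-edge-colorable, so assume $K\le n$. Color classes are bipartite, so small $n$ is covered by the choice of $C$.

Add an isolated vertex if necessary, and identify the vertices of the colored graph $G$ with $\mathbb Z_N$, where $N$ is odd. Let the colors be $0,\dots,K-1\in\mathbb Z_N$. Take $G$, an identically colored copy with vertices $v'$, and new vertices $x_a,y_a$ for $a\in\mathbb Z_N$. For each $v\in\mathbb Z_N$ and each color $c$, add in color $c$

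- the edge $x_{v+c}y_{v+2c}$, if $c$ appears at $v$ in $G$;
- the edges $vx_{v+c}$ and $v'y_{v+2c}$, otherwise.

Every vertex now meets every color exactly once. Since $2$ is invertible modulo $N$, the ends of a new edge determine $v$ and $c$, so the graph is simple. Apply Theorem 3 to this $K$-regular graph on $4N$ vertices, and restrict the resulting subgraphs to $G$. ∎

**Proof of Theorem 1 from Theorem 2.** It suffices to solve the weighted problem for $K\le n$. Using unit weights and trying every $K$ then gives the chromatic index.

Let $G=(V,E)$ and $t=\lceil Cn^{39/40}\rceil$. Enumerate all $t$-tuples of bipartitions of $V$, and all nonnegative integers $K_1,\dots,K_t$ with sum $K$. There are $2^{O(nt)}$ choices. Fix one.

For $F\subseteq E$ and $f:V\times[t]\to\{0,\dots,n\}$, let $W(F,f)$ be the maximum total weight of disjoint sets $F_1,\dots,F_t\subseteq F$ such that

- every edge of $F_i$ crosses the $i$-th bipartition, and
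- $\deg_{F_i}(v)\le f(v,i)$ for all $v$ and $i$.

Put $f_0(v,i)=K_i$. By Kőnig's theorem and Theorem 2, the maximum of $W(E,f_0)$ over all choices equals the maximum weight of a $K$-edge-colorable subgraph.

If $|F|\le1$, then $W(F,f)$ is computed directly. Otherwise split $F$ into halves $F'$ and $F''$. Then
$$W(F,f)=\max_{0\le f'\le f}\bigl(W(F',f')+W(F'',f-f')\bigr).$$
Indeed, solutions for the two terms combine into a solution for $(F,f)$. Conversely, given a solution for $(F,f)$, take $f'(v,i)=\deg_{F_i\cap F'}(v)$.

Evaluate this recursion without storing a table. It has depth $O(\log n)$ and branching at most $2(n+1)^{nt}$, so it takes time $2^{O(nt\log^2n)}$ and polynomial space. Each call can return an optimal solution. Finally, the $t$ bipartite graphs are edge-colored in polynomial time. ∎

## 3. Setup for Theorem 3

Let $G$ be a $\Delta_0$-regular graph on a set $V$ of $n$ vertices, with a fixed 1-factorization. Throughout, $n$ is sufficiently large. Put $q=n^{1/40}$. If $\Delta_0\le q^{39}$, the 1-factorization itself proves the theorem. So assume $\Delta_0>q^{39}=n/q$, and set
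$$\lambda=\frac{\Delta_0}{20q},\qquad r=\lceil4q\ln n\rceil,\qquad L=\lceil\ln^2n\rceil,$$
$$g=\lfloor\Delta_0/q^9\rfloor,\qquad d=2Lg,\qquad \rho=q^{-1.1},\qquad \eta=q^{-2.4}.$$
Thus $\lambda\ge q^{38}/20$, $d\ge q^{30}$ and $\sqrt n=q^{20}$. The notation $\tilde O$ hides powers of $\log n$, and $\|\cdot\|$ is the maximum norm.

The proof has three stages.

1. We group the vertices into few parts and set aside a few perfect matchings, so that the edge counts between parts have a convenient form. Only this stage uses the 1-factorization.
2. We split the remaining edges randomly into about $q^9$ bipartite graphs. Each is nearly $g$-regular, and has exactly the right degree sum on each side of each part.
3. We exchange edges between these graphs to make them exactly $g$-regular.

An event holds *whp* if it fails with probability $n^{-\omega(1)}$. We consider only polynomially many such events, with uniform bounds, so they hold simultaneously. We use Hall's theorem, integrality of network flows, Chernoff bounds, and the following three facts.

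**(S) Sunflowers** ([3], improving [2]). There is a constant $C_0$ such that, for $p,h\ge2$, every family of at least $(C_0p\log h)^h$ distinct $h$-element sets contains $p$ sets whose pairwise intersections are all equal.

**(C1) McDiarmid's inequality.** Let $Z$ be a function of independent variables, such that changing the $a$-th variable changes $Z$ by at most $c_a$. Then whp $|Z-\mathbb EZ|\le(\sum_a c_a^2)^{1/2}\ln n$.

**(C2) Random partitions.** Partition several disjoint sets, independently and uniformly, into labeled blocks of prescribed sizes. Suppose $Z$ depends only on the labels of $h$ specified elements, and changing one label changes $Z$ by at most 1. Then whp $|Z-\mathbb EZ|\le\sqrt h\ln n$.

For (C2), expose the $h$ labels one at a time. Two outcomes of a step can be coupled by a transposition, so the martingale increments are at most 2, and Azuma's inequality applies.

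## 4. A balanced quotient

Call vertices $u,z$ *friends* if $|N_G(u)\cap N_G(z)|\ge\lambda$. Friendship always refers to $G$.

**Lemma 4.** There is a partition $V=Q_1\cup\dots\cup Q_r$, with empty sets allowed, such that any two vertices in the same set have at least $0.8\Delta_0$ common friends.

*Proof.* Say that $w$ *serves* $v$ if at most $\Delta_0/10$ neighbors of $w$ are not friends of $v$. For every $v$,
$$\sum_{w\in N(v)}\bigl|\{z\in N(w):z\text{ is not a friend of }v\}\bigr|\le n\lambda\le\Delta_0^2/20.$$
So at least $\Delta_0/2\ge n/(2q)$ vertices serve $v$.

Choose $w_1,\dots,w_r$ independently and uniformly. The probability that none serves $v$ is at most $e^{-r/(2q)}\le n^{-2}$. Hence some choice serves every vertex. Put each $v$ in a set $Q_a$ such that $w_a$ serves $v$. Two vertices of $Q_a$ have at least $0.8\Delta_0$ common friends in $N(w_a)$. ∎

We will choose an exceptional set $X\subseteq V$. Relative to $X$ we use the following terms.

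- The *parts* are the nonempty sets $Q_a\setminus X$. The *singletons* are the sets $\{x\}$ with $x\in X$. Both are called *nodes*.
- A *class* is an unordered pair of nodes, possibly equal, at least one of which is a part. Every edge not inside $X$ belongs to one class.
- The *quotient* of a subgraph with no edge inside $X$ is the vector counting its edges in each class. We also view it as a multigraph on the nodes.
- A *type* is a nonnegative integer vector indexed by the classes in which, viewed as a multigraph, every node $A$ has degree $|A|$. Loops count twice.

In particular, the quotient of a perfect matching with no edge inside $X$ is a type.

For a spanning subgraph $H$, put $e_H(A,B)=\sum_{v\in A}\deg_H(v,B)$. Note that $e_H(A,A)$ counts each edge inside $A$ twice. For $v$ in a part $P$, put
$$\omega_H(v)=\sum_{\text{parts }B}\frac{\deg_H(v,B)}{e_H(P,B)},$$
where $0/0=0$.

**Lemma 5.** There are a set $X$ and a $\Delta$-regular graph $H$, obtained from $G$ by deleting $o(\lambda)$ matchings of the 1-factorization, such that:

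1. $|X|=\tilde O(q^{4.4})$, every part has even size, and $H$ has no edge inside $X$;
2. $\omega_H(v)\le2\eta$ for every $v\notin X$;
3. $\Delta=dT$ for an integer $T$, and the quotient of $H$ is $d(m_1+\dots+m_T)$ for some types $m_1,\dots,m_T$.

*Proof.* Put $s=\lceil dq^{5.5}\rceil$. Start with $H=G$, and let $X$ contain one vertex from each $Q_a$ of odd size. Apply the following rules as long as possible.

- If $v\notin X$ and $\omega_H(v)>\eta$, move $v$ and one more vertex of its part to $X$.
- If a remaining matching $M$ satisfies $\sum_{\text{parts }A,B}e_M(A,B)/e_H(A,B)>1/(2s)$, delete $M$ from $H$.
- If a remaining matching has an edge inside $X$, delete it from $H$.

Let $\phi(x)=1+\frac12+\dots+\frac1x$, with $\phi(0)=0$, and consider the potential
$$\Phi=\sum_{a,b\in[r]}\phi\bigl(e_H(Q_a\setminus X,Q_b\setminus X)\bigr).$$
It never increases, and its initial value is at most $\Phi_0=r^2(1+2\ln n)=\tilde O(q^2)$. Since $\phi(x)-\phi(x-y)\ge y/x$, the first rule decreases $\Phi$ by more than $\eta$, and the second by more than $1/(2s)$. At termination, therefore,
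$$|X|\le r+2\Phi_0/\eta=\tilde O(q^{4.4}),$$
and at most $2s\Phi_0+|X|^2$ matchings have been deleted. Property 1 holds, and $X$ is now fixed.

The number of classes is $R\le r^2+r|X|=\tilde O(q^{5.4})$. Put $h=\lceil2R\log_2n\rceil$. The quotient of a union of remaining matchings has entries smaller than $n^2$, so it takes at most $2^h$ values.

Take any $s$ remaining matchings. Among their $h$-element subfamilies, at least
$$\binom sh2^{-h}\ge\Bigl(\frac s{2h}\Bigr)^h\ge(C_0d\log h)^h$$
have unions with the same quotient. Apply (S) with $p=d$, and remove the common intersection. We obtain $d$ disjoint nonempty families of matchings, with the same size $b$ and the same quotient. Call their union a *bundle*. It has $db$ matchings, and its quotient is $d$ times a sum of $b$ types.

Extract disjoint bundles until fewer than $s$ matchings are left over, and delete the leftover matchings from $H$. This gives property 3. Since the second rule did not apply, this last deletion leaves at least half of $e_H(A,B)$ for all parts $A,B$. This gives property 2.

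The total number of deleted matchings is at most
$$2s\Phi_0+|X|^2+s=\tilde O(\Delta_0q^{-1.5})=o(\lambda).\qquad∎$$

Fix $X$ and $H$. Write $e=e_H$, $\omega=\omega_H$ and $U=V\setminus X$. Put
$$t=2TL=\Delta/g=(1+o(1))q^9.$$
**We will partition $H$ into $t$ bipartite $g$-regular spanning subgraphs.** Together with the deleted matchings, this gives $t+o(\lambda)\le n/q$ subgraphs and proves Theorem 3.

**Lemma 6.** There are $2T$ directed multigraphs on the nodes, indexed by $\tau\in[2T]$, with the following properties. Here $\mu_\tau(A,B)$ is the number of arcs from $A$ to $B$.

1. $\sum_\tau\mu_\tau(A,B)=e(A,B)/d$.
2. $|\mu_\tau(A,B)-e(A,B)/(2\Delta)|\le2$.
3. For every $\tau$, each singleton meets exactly one arc, and each part $P$ satisfies $\sum_B\mu_\tau(P,B)=\sum_B\mu_\tau(B,P)=|P|/2$.

*Proof.* Choose the types in Lemma 5(3) to minimize the sum of the squares of all their entries. We claim that any two of them differ by at most 2 in every coordinate.

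Suppose that $z=m_a-m_b$ has $z(c)\ge3$ for some class $c$. Represent the positive entries of $z$ by red edges and the negative entries by blue edges. At each node the red and blue degrees are equal. Pairing red ends with blue ends decomposes the edges into closed alternating trails.

Some closed alternating trail contains some, but not all, of the red copies of $c$. To see this, take a trail containing one copy. If it contains all of them, then two copies are traversed starting from the same node. The segment from just before the first to just before the second is as required.

Let $\gamma$ count the edges of this trail, with red positive and blue negative. Then $m_a-\gamma$ and $m_b+\gamma$ are types. Substituting them changes the sum of squares by $-2\langle\gamma,z-\gamma\rangle$. Every term of this inner product is nonnegative, and the term for $c$ is positive. This contradicts minimality and proves the claim. In particular, every entry of $m_a$ is within 2 of its average over $a$.

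Orient each $m_a$ as follows. A loop contributes one to both the indegree and the outdegree. Pair off parallel non-loop edges and orient each pair in opposite directions. In the remaining graph, parts have even degree and singletons have degree one. Decompose it into cycles and paths with singleton ends, and orient each consistently.

Take these $T$ orientations and their $T$ reversals. Properties 1 and 3 are immediate. For $A\ne B$, the average multiplicity of the class $\{A,B\}$ is $e(A,B)/\Delta$, and its two directions are used equally up to a difference of one. The average number of loops at $A$ is $e(A,A)/(2\Delta)$. Property 2 follows in both cases. ∎

Call an edge of $H$ *thick* if its ends lie in parts $A,B$, possibly equal, with $e(A,B)\ge8\Delta$. The number of non-thick edges at a vertex $v\in U$ is at most
$$|X|+8\Delta\,\omega(v)\le|X|+16\eta\Delta=o(\lambda).\tag{1}$$

## 5. Splitting into nearly regular bipartite graphs

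We will choose sign functions $\sigma_1,\dots,\sigma_L:U\to\{+1,-1\}$. An arc $u\to v$ *fits* $j$ if

- $u\in X$ or $\sigma_j(u)=+1$, and
- $v\in X$ or $\sigma_j(v)=-1$.

Two vertices of $U$ are *$(j,k)$-alike* if they agree in both $\sigma_j$ and $\sigma_k$. We allow $j=k$.

**Lemma 7.** There are sign functions, each positive on exactly half of every part, and oriented graphs $D_1,\dots,D_L$ that partition $E(H)$, with the following properties.

- **(a)** Every arc of $D_j$ fits $j$. For all nodes $A,B$, exactly $e(A,B)/(2L)$ arcs of $D_j$ go from $A$ to $B$.
- **(b)** Every $v\in U$ satisfies $|\deg_{D_j}(v)-\Delta/L|\le4\rho\Delta$.
- **(c)** For every part $P$ and distinct $j,k,l$, each of the eight patterns of $(\sigma_j,\sigma_k,\sigma_l)$ occurs on at least $|P|/16$ vertices of $P$.
- **(d)** Any two distinct $(j,k)$-alike vertices $u,v$ in the same part have at least $\Delta/10$ common friends in $U\setminus\{u,v\}$ that are $(j,k)$-alike to them.
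- **(e)** For any two distinct $(j,k)$-alike friends $u,z\in U$, there are at least $\lambda/(10L^2)$ vertices $w$ such that $uw$ is a thick edge of $D_j$ and $wz$ is a thick edge of $D_k$, ignoring directions.

*Proof.* Pair up the vertices within each part. Independently for each pair, give one vertex a uniform sign vector in $\{\pm1\}^L$ and its partner the opposite vector. Write $\sigma(v)$ for the vector of $v$.

Give every edge a reference direction. In a class $\{A,B\}$ with $A\neq B$, all edges get the same direction. Each class has $2L$ *bins*, namely $(j,\text{forward})$ and $(j,\text{backward})$ for $j\in[L]$. Putting an edge in a bin means putting it in $D_j$ with that direction. An edge *fits* a bin if the resulting arc fits $j$.

An edge fits any given bin with probability at least $1/4$. For each $j$ it fits at most one of the two bins, and it fits one with probability at least $1/2$. These events are independent for different $j$. Hence whp every edge fits at least $L/4$ bins.

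*Phase one.* Each edge is independently *held back* with probability $\rho$. Each edge also chooses an independent uniform ordering of its bins. If it is not held back, it goes to the first bin that it fits, or to the first bin if it fits none.

The experiment is invariant under permuting and negating the sign functions. So an edge goes to each bin with probability $(1-\rho)/(2L)$. Using only the symmetries that fix $\sigma(v)$, we also see that, conditional on $\sigma(v)$, each edge at $v\in U$ goes to $D_j$ with probability $(1-\rho)/L$.

*Phase two, and property (a).* Fix a class with $N>0$ edges. By Lemma 5(3), $N$ is a multiple of $d=2Lg$. Every vertex of $U$ meets at most $4\eta N$ of these edges. For a class between parts, this follows from Lemma 5(2). For a class with a singleton, it follows from $\eta N\ge1$.

Consider any count of edges in this class in which the contribution of an edge depends only on its own random choices and the signs of its ends. In (C1), each pair of vertices has influence at most $8\eta N$, and these influences sum to at most $2N$. The choices of each edge have influence at most 1. Thus
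$$\sum_a c_a^2\le16\eta N^2+N\le17\eta N^2,$$
and whp the count is within $\sqrt{17\eta}\,N\ln n=o(\rho N/L)$ of its mean. Consequently, whp:

- $(1+o(1))\rho N$ edges are held back;
- each bin needs $(1+o(1))\rho N/(2L)$ more edges to reach exactly $N/(2L)$, and we call this number its *demand*;
- for each bin, at least $\rho N/5$ held-back edges fit it;
- for any ten bins with distinct indices $j$, at least $0.9\rho N$ held-back edges fit at least one of them, since $(3/4)^{10}<0.06$.

The demands are positive integers whose sum is the number of held-back edges. We check Hall's condition for a nonempty set $\mathcal B$ of bins.

- If $|\mathcal B|<20$, its demand is $o(\rho N)$, and any one of its bins supplies enough edges.
- If $20\le|\mathcal B|\le7L/4$, its demand is at most $(7/8+o(1))\rho N$, and it contains ten bins with distinct indices.
- If $|\mathcal B|>7L/4$, every held-back edge fits a bin of $\mathcal B$.

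So the held-back edges can be put in bins that they fit, meeting all demands exactly. Doing this in every class gives (a). When $A=B$, both bins with index $j$ contribute, and $e(A,A)=2N$.

*Property (b).* Condition on $\sigma(v)$. By (C1), whp phase one gives $D_j$ a total of $(1-\rho)\Delta/L+O(\sqrt n\ln n)$ edges at $v$. Whp at most $2\rho\Delta$ edges at $v$ are held back. This proves (b).

*Property (c).* Since $\Delta>|X|$, some part $B$ has $e(P,B)>0$. Hence $\sum_{v\in P}\omega(v)\ge1$, and so $|P|\ge1/(2\eta)$. Each of the $|P|/2$ pairs independently contains a vertex with a given pattern with probability $1/4$. A Chernoff bound proves (c).

*Property (d).* Condition on $\sigma(u)$ and $\sigma(v)$. By Lemma 4, at least $0.7\Delta$ common friends lie in $U$ and outside the pairs of $u$ and $v$. Each is $(j,k)$-alike to them with probability at least $1/4$. Now apply (C1).

*Property (e).* Condition on $\sigma(u)$ and $\sigma(z)$. By Lemma 5 and (1), at least $\lambda/2$ vertices $w$ outside the pairs of $u$ and $z$ are joined to both by thick edges of $H$.

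For each such $w$, with probability at least $1/4$ we have $\sigma_j(w)=-\sigma_j(u)$ and $\sigma_k(w)=-\sigma_k(z)$. Given signs with this property, phase one puts $uw$ in $D_j$ and $wz$ in $D_k$ with probability at least $(1-\rho)^2/L^2$. The expected number of successes is therefore at least $\lambda/(9L^2)$. By (C1), the deviation is whp $O(\sqrt n\ln n)=o(\lambda/L^2)$. ∎

Fix the signs and the graphs $D_j$. A *$(j,k)$-cell* is a maximal set of $(j,k)$-alike vertices within one part. Define
$$\Lambda_{jk}=\{y\in\mathbb Z^U:y\text{ sums to zero on every }(j,k)\text{-cell}\},\qquad\Lambda_j=\Lambda_{jj}.$$
Then $\Lambda_{jk}=\Lambda_{kj}\subseteq\Lambda_j\cap\Lambda_k$. Let $I=[2T]\times[L]$, so that $|I|=t$, and put
$$\nu=\frac{\lambda}{320t^4}=\Omega(q^2).$$

**Lemma 8.** There are spanning subgraphs $G_i$ ($i\in I$) that partition $E(H)$, and pairwise disjoint sets $S(i,i')\subseteq E(G_i)$ ($i\ne i'$), with the following properties. We write $i=(\tau,j)$ and $i'=(\tau',k)$.

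- **(a)** $G_i$ has a bipartition that agrees with $\sigma_j$ on $U$. Every vertex of $X$ has degree $g$ in $G_i$.
- **(b)** The error vectors $\varepsilon_i=(\deg_{G_i}(v)-g)_{v\in U}$ satisfy $\varepsilon_i\in\Lambda_j$, $\|\varepsilon_i\|\le3\rho d$ and $\sum_i\varepsilon_i=0$.
- **(c)** The ends of every edge of $S(i,i')$ lie in $U$ and differ in both $\sigma_j$ and $\sigma_k$. The maximum degree of $S(i,i')$ is at most $4g/t$.
- **(d)** For distinct $(j,k)$-alike friends $u,z\in U$, at least $\nu$ vertices $w$ satisfy $uw\in S(i,i')$ and $wz\in S(i',i)$.

*Proof.* For every $j$ and every ordered pair of nodes $(A,B)$, take the arcs of $D_j$ from $A$ to $B$. Partition them, independently and uniformly, into blocks of sizes $g\mu_\tau(A,B)$ for $\tau\in[2T]$. The sizes add up correctly by Lemmas 6(1) and 7(a). Put block $\tau$ in $G_{(\tau,j)}$.

*Exact counts.* In $G_{(\tau,j)}$, a vertex of $U$ has only outgoing arcs if its sign $\sigma_j$ is positive, and only incoming arcs otherwise. By Lemma 6(3), a vertex of $X$ has exactly $g$ arcs, all outgoing or all incoming. This proves (a).

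Also by Lemma 6(3), the degrees on each half of a part $P$ under $\sigma_j$ sum to $g|P|/2$. Thus $\varepsilon_i\in\Lambda_j$. Since $tg=\Delta$, we have $\sum_i\varepsilon_i=0$.

*Size of the errors.* An arc of $D_j$ from $A$ to $B$ enters $G_{(\tau,j)}$ with probability $p_\tau(A,B)=d\mu_\tau(A,B)/e(A,B)$. By Lemma 6(2),
$$\Bigl|p_\tau(A,B)-\frac1{2T}\Bigr|\le\frac{2d}{e(A,B)}.\tag{2}$$
Fix $v\in U$. Sum (2) over the arcs joining $v$ to $U$, and use the trivial bound 1 for the arcs joining $v$ to $X$. This gives
$$\Bigl|\mathbb E\deg_{G_i}(v)-\frac{\deg_{D_j}(v)}{2T}\Bigr|\le2d\,\omega(v)+|X|=o(\rho d).$$
By Lemma 7(b), $\deg_{D_j}(v)/(2T)$ is within $2\rho d$ of $g$. By (C2), the random deviation is whp at most $\sqrt n\ln n=o(\rho d)$. This proves (b).

*Paths of length two.* Fix $i,i',u,z$ as in (d), and let $W$ be the set of vertices given by Lemma 7(e). By (2), a thick arc receives any given label $\tau$ with probability at least $1/(4T)$. Nonempty blocks have at least two elements, so two distinct thick arcs receive two given labels with probability at least $1/(32T^2)$. Hence the number of $w\in W$ with $uw\in G_i$ and $wz\in G_{i'}$ has mean at least $|W|/(32T^2)$.

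By (C2), its deviation is whp at most $\sqrt{2|W|}\ln n$. This is $o(|W|/T^2)$, because $\sqrt{|W|}=\Omega(q^{19}/L)$ and $T^2\le q^{18}$. So whp the number of such $w$ is at least
$$\frac{|W|}{64T^2}\ge\frac{\lambda}{160t^2}.\tag{3}$$
Fix graphs $G_i$ with all these properties.

*The sets $S(i,i')$.* Give every edge an independent uniform tag in $I$. Let $S(i,i')$ consist of the edges of $G_i$ with tag $i'$ whose ends lie in $U$ and differ in both $\sigma_j$ and $\sigma_k$. Since $\rho d=o(g)$, every $G_i$ has maximum degree at most $2g$. Since $g/t\ge q^{20}$, a Chernoff bound gives (c) whp.

Consider a path $uwz$ counted in (3). We have $\sigma_j(w)=-\sigma_j(u)$ and $\sigma_k(w)=-\sigma_k(z)$. As $u$ and $z$ are $(j,k)$-alike, the ends of both edges differ in both signs. These paths are edge-disjoint, and each gets the required two tags with probability $1/t^2$. The expected number that do is at least $2\nu$, so a Chernoff bound gives (d) whp. ∎

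## 6. Correcting the degrees

We first decide how much degree each graph should pass to each other graph at each vertex. We then carry out these transfers by exchanging edges.

Let $J$ be a finite set with a map $j:J\to[L]$. Let $\xi_a\in\Lambda_{j(a)}$, for $a\in J$, be vectors with sum zero. A *transfer plan* for them is a family of vectors $y_{ab}$ such that
$$y_{ab}\in\Lambda_{j(a)j(b)},\qquad y_{ba}=-y_{ab},\qquad\sum_by_{ab}=\xi_a.$$

**Lemma 9.** Suppose the image of $j$ contains $1,2,3$, and $\|\xi_a\|\le D$ for all $a$. Then there is a transfer plan with $\|y_{ab}\|=O(|J|D)$.

*Proof.* We use the following operation, for distinct $k,l,p\in[L]$ and $y\in\mathbb Z^U$. In each $(k,l)$-cell, redistribute the sum of $y$, in integers and as evenly as possible, over the vertices with $\sigma_p=+1$. Call the result $y^*$.

By Lemma 7(c), $\|y^*\|\le16\|y\|$. By construction, $y-y^*\in\Lambda_{kl}$. If $y\in\Lambda_k$, then $y^*\in\Lambda_k$. Since $y^*$ vanishes where $\sigma_p=-1$, it then follows that $y^*\in\Lambda_{kp}$. Likewise, $y\in\Lambda_l$ implies $y^*\in\Lambda_{lp}$.

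Think of each $a$ as holding $\xi_a$. Choose $a_1,a_2,a_3\in J$ with indices $1,2,3$ respectively. Every $a\notin\{a_1,a_2\}$ sends away all that it holds, as follows.

- If $j(a)\in\{1,2\}$, it sends $\xi_a$ to $a_{j(a)}$.
- Otherwise, apply the operation with $(k,l,p)=(j(a),1,2)$. Send $\xi_a-\xi_a^*\in\Lambda_{j(a)1}$ to $a_1$, and $\xi_a^*\in\Lambda_{j(a)2}$ to $a_2$.

Now $a_1$ holds a vector $y\in\Lambda_1$, and $a_2$ holds $-y\in\Lambda_2$. Moreover $\|y\|=O(|J|D)$. Apply the operation to $y$ with $(k,l,p)=(1,2,3)$. Send $y-y^*\in\Lambda_{12}$ directly from $a_1$ to $a_2$. Send $y^*\in\Lambda_{13}\cap\Lambda_{23}$ from $a_1$ to $a_3$, and then on to $a_2$.

Every element now holds zero. Let $y_{ab}$ be the net amount sent from $a$ to $b$. ∎

This plan puts too much load on a few pairs. The next lemma spreads the load.

**Lemma 10.** The vectors $\varepsilon_i$ of Lemma 8, with the map $(\tau,j)\mapsto j$, have a transfer plan with $\max\|y_{ii'}\|=o(\lambda/t^2)$.

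*Proof.* Put $D=3\rho d$ and $E_j=\sum_\tau\varepsilon_{(\tau,j)}$. Apply Lemma 9 with $J=[L]$ to the vectors $E_j$. This gives a plan $(z_{jk})$ with $\|z_{jk}\|=O(LTD)$. Define real vectors
$$y^0_{(\tau,j),(\tau',k)}=\frac{z_{jk}}{(2T)^2}+\mathbf 1_{j=k}\,\frac{\varepsilon_{(\tau,j)}-\varepsilon_{(\tau',j)}}{2T}.$$
They are antisymmetric, sum to zero on every $(j,k)$-cell, and have norm $O(LD/T)$. Their sum over $(\tau',k)$ is
$$\frac{E_j}{2T}+\varepsilon_{(\tau,j)}-\frac{E_j}{2T}=\varepsilon_{(\tau,j)}.$$

For each unordered pair $\{i,i'\}$, round each entry of $y^0_{ii'}$ up or down so that all cell sums remain zero. Call the result $y^1_{ii'}$, and put $y^1_{i'i}=-y^1_{ii'}$.

For $i=(\tau,j)$, the residual vector $\varepsilon_i-\sum_{i'}y^1_{ii'}$ lies in $\Lambda_j$ and has norm at most $t$. The residual vectors sum to zero. By Lemma 9 they have a plan $y^2$ of norm $O(t^2)$.

Then $y=y^1+y^2$ is a plan for the $\varepsilon_i$. Since $d=\Delta/T$ and $t=2TL$, its norm is
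$$O\Bigl(\frac{LD}{T}+t^2\Bigr)=O\Bigl(\frac{L^3\rho\Delta+t^4}{t^2}\Bigr).$$
Finally, $L^3\rho\Delta=O(L^3q^{-0.1}\lambda)=o(\lambda)$ and $t^4=O(q^{36})=o(\lambda)$. ∎

**Completion of the proof of Theorem 3.** Take the plan from Lemma 10, and let $Y=o(\lambda/t^2)$ bound its norms. Fix an unordered pair of distinct indices $i=(\tau,j)$ and $i'=(\tau',k)$. Form a network on $U$ with unit capacities:

- direct the edges of $S(i,i')$ from $\sigma_j=+1$ to $\sigma_j=-1$;
- direct the edges of $S(i',i)$ from $\sigma_j=-1$ to $\sigma_j=+1$.

If $u,z$ are distinct $(j,k)$-alike friends, the network has at least $\nu$ directed two-edge paths from $u$ to $z$. This is Lemma 8(d), applied to $(i,i')$ when $\sigma_j(u)=+1$ and to $(i',i)$ otherwise. By Lemma 8(c), every arc lies in at most $16g/t$ directed two-edge paths.

We claim that there is a feasible flow whose net outflow at every $v\in U$ is
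$$b(v)=\sigma_j(v)\,y_{ii'}(v).$$
The vector $b$ sums to zero on every $(j,k)$-cell. So it splits into unit demands, each from a source $u$ to a sink $v$ in the same cell, with every vertex in at most $Y$ demands.

Divide each demand equally among the at least $\Delta/10$ common friends $z$ given by Lemma 7(d). Route each share in two hops, from $u$ to $z$ and from $z$ to $v$. An ordered pair of vertices carries at most $10Y/\Delta$ as a first hop, and at most the same as a second hop. Divide its total equally among its directed two-edge paths. The load on any arc is then at most
$$\frac{16g}{t}\cdot\frac{20Y}{\Delta\nu}=\frac{320Y}{t^2\nu}=O\Bigl(\frac{Yt^2}{\lambda}\Bigr)=o(1).$$
This proves the claim.

By flow integrality, some set $F$ of arcs has net outflow $b$. Move the edges of $F\cap S(i,i')$ from $G_i$ to $G_{i'}$, and the edges of $F\cap S(i',i)$ from $G_{i'}$ to $G_i$.

At a vertex with $\sigma_j(v)=+1$, outgoing arcs of $F$ leave $G_i$ and incoming arcs enter it. At a vertex with $\sigma_j(v)=-1$, the roles are reversed. In both cases $\deg_{G_i}(v)$ decreases by $\sigma_j(v)b(v)=y_{ii'}(v)$. Correspondingly, $\deg_{G_{i'}}(v)$ decreases by $y_{i'i}(v)$. By Lemma 8(c), both graphs keep their bipartitions, and no degree in $X$ changes.

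Different unordered pairs use disjoint edge sets, so all these exchanges can be made simultaneously. Afterwards, the degree of $v\in U$ in $G_i$ is
$$g+\varepsilon_i(v)-\sum_{i'}y_{ii'}(v)=g.$$
Vertices of $X$ still have degree $g$. Thus $H$ is partitioned into $t$ bipartite $g$-regular spanning subgraphs. This proves Theorem 3, and with it Theorems 2 and 1. ∎

## 7. Remarks

Randomness is used only to prove that the decomposition exists. The algorithm is just the deterministic recursion of Section 2.

We have not optimized the exponent, and the constants are far too large for practical use. We leave open whether the chromatic index can be computed in time $2^{\tilde O(n)}$.
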